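\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{nota}{Notation}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dis}{dist}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\arcsinh}{arcsinh}
\newcommand{\HH}{\mathbb{H}^2}
\newcommand{\Psl}{\mathrm{PSL}(2,\mathbb{R})}

\title{Almost all surface group representations of nonzero Euler class are branched hyperbolic holonomies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
It has been asked whether almost every representation of a closed surface group in $\Psl$ with nonzero Euler class is the holonomy of a branched hyperbolic structure. We prove that it is, in every genus $g\ge2$, and that one cone point is enough. The same method answers Bowditch's question on simple closed curves, and proves Goldman's ergodicity conjecture, for $g\ge3$ and Euler class $|e|\le g/7$.
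\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and Main Theorem}

Let $S$ be a closed oriented surface of genus $g\ge2$ with base point $*$. Put $\pi=\pi_1(S,*)$ and $G=\Psl$. A representation $\rho:\pi\to G$ has an \emph{Euler class} $e(\rho)\in\mathbb{Z}$. The number $2\pi e(\rho)$ is the integral over $S$ of the area form pulled back by any piecewise smooth $\rho$-equivariant map $\widetilde S\to\HH$. Goldman \cite{G88} showed that the components of $\Hom(\pi,G)$ are indexed by the Euler classes $|e|\le 2g-2$. The two extremal components consist of the \emph{Fuchsian}, that is, discrete and faithful, representations. We write $\mathcal{M}^e$ for the space of conjugacy classes of non-elementary representations of Euler class $e$. The mapping class group $\Mod(S)$ acts on it and preserves the symplectic volume, to which all measure statements refer.

A \emph{branched hyperbolic structure} on $S$ is a hyperbolic metric with finitely many cone points, whose angles are multiples of $2\pi$. It has a developing map $\widetilde S\to\HH$, which we allow to have either orientation, and a holonomy $\rho:\pi\to G$. Its area is $2\pi|e(\rho)|$, so $e(\rho)\ne0$. We call a representation \emph{totally hyperbolic} if it sends every essential simple closed curve to a hyperbolic element.

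It is known that a representation of nonzero Euler class need not be a holonomy. Tan \cite{Tan} found an example in genus three and raised the question whether holonomies are dense. Mathews \cite{Mat} asked whether they have full measure. He proved that, for $|e|=2g-3$, almost every representation with an elliptic non-separating simple closed curve is a holonomy. Faraco \cite{Far} extended this work and settled genus two. To my knowledge the question was open for every non-extremal $e\ne0$ in every genus $g\ge3$.

Two further problems concern the same spaces. Goldman \cite{G06} conjectured that $\Mod(S)$ acts ergodically on the non-extremal components. Bowditch's question \cite{Bow}, in its form for closed surfaces, asks whether a totally hyperbolic representation must be Fuchsian. March\'e and Wolff \cite{MW} resolved both problems in genus two, where $\mathcal{M}^0$ turns out to be exceptional. In all genera they reduced the first problem to the second (Theorem \ref{MW} below). I recall that Souto announced ergodicity for $e=0$ and $g\ge3$, and that Deroin and Tholozan announced work on branched holonomies. I know of no published proofs of these announcements and do not use them.

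Our main result is the following.

\begin{thm}\label{main}
Let $g\ge2$ and $0<|e|\le 2g-2$. There is an open subset of $\mathcal{M}^e$ of full measure, every point of which is the holonomy of a branched hyperbolic structure with at most one cone point.
\end{thm}

The main step is a statement about individual representations.

\begin{thm}\label{TH}
Every totally hyperbolic representation $\rho$ is the holonomy of a branched hyperbolic structure with at most one cone point. Moreover
\[ |e(\rho)|\ge \frac{2-\sqrt2}{4}\,g>\frac g7 .\]
\end{thm}

\begin{cor}\label{erg}
Let $|e|\le g/7$. Every representation of Euler class $e$ sends some essential simple closed curve to a non-hyperbolic element. If $g\ge3$, then $\Mod(S)$ acts ergodically on $\mathcal{M}^e$.
\end{cor}

Note that Theorem \ref{main} covers every nonzero Euler class, while Corollary \ref{erg} is a partial result. We do not prove Goldman's conjecture or answer Bowditch's question for $g/7<|e|<2g-2$.

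The method shares the idea of selecting generators with Hou's proof \cite{Hou} that two-generator Kleinian groups of small Hausdorff dimension are classical Schottky groups. There a displacement inequality prevents two generators from both being short. The generators are then changed by Nielsen moves until a fundamental domain can be read off from them. We argue analogously for representations which need not be discrete. Hyperbolicity of simple closed curves replaces small dimension, and a simple polygon replaces the disjoint circles. There are three steps.

In the first step we show that a totally hyperbolic representation satisfies a displacement inequality on every handle. This rests on a trace reduction due to Goldman \cite{G03}.

In the second step we select generators of least total displacement, allowing limits. The inequality keeps the limit from degenerating. Least length systems of loops are a familiar tool, for instance in \cite{EW,Wh}. We show that two sides of the resulting polygon cannot cross, by adapting the classical argument that a shortest travelling salesman tour does not cross itself \cite{Fl}. A separate argument excludes repeated vertices.

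In the last step we apply the displacement inequality again, now on the branched surface. This bounds its area from below in terms of its genus.

Section 2 fixes notation, and Section 3 proves the displacement inequality. Section 4 gives a sufficient condition for a representation to be a holonomy. The generators are selected in Section 5, and Section 6 shows that they meet this condition. Section 7 contains the area bound, and Section 8 completes the proofs.

\section{Notations}

Fix a point $x\in\HH$.

\begin{nota}\text{}
\begin{itemize}
\item For $\gamma\in\pi$ put $|\gamma|_\rho=\dis(x,\rho(\gamma)x)$. We drop $\rho$ when it is clear.
\item A \emph{handle pair} is a free basis $(a,b)$ of the fundamental group of a one-holed torus embedded in $S$ and containing $*$. Two simple loops which meet only at $*$, and cross there, form a handle pair. For a handle pair, the elements $a$, $b$, $ab$ and $[a,b]$ are represented by essential simple closed curves.
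\item $\kappa(a,b)$ is the trace of the commutator of lifts of $\rho(a),\rho(b)$ to $\mathrm{SL}(2,\mathbb{R})$. It depends neither on the lifts nor on the basis of the handle group.
\end{itemize}
\end{nota}

\begin{nota}\text{}
\begin{itemize}
\item A \emph{system} $\Sigma$ is a set of $2g$ simple loops at $*$, disjoint elsewhere, which cut $S$ into a disc $D$. Thus $D$ is a $4g$-gon. Its boundary reads a cyclic word $w=s_1\cdots s_{4g}$, trivial in $\pi$, in which each loop occurs once with each orientation.
\item An \emph{arc} is a nonempty proper cyclic subword of $w$. It joins two corners of $D$. The diagonal between these corners is a simple loop in $S$, which represents the product of the letters of the arc.
\item An arc \emph{splits} the loop $s$ if it contains exactly one of the two sides $s^{\pm1}$. It is \emph{balanced} if it splits no loop. An arc and its complement split the same loops, so we also say that a pair of corners splits $s$.
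\item The \emph{polygon} $P(\rho,\Sigma)$ is the closed broken geodesic with successive vertices $\rho(s_1\cdots s_j)x$. A side labelled $s^{\pm1}$ has length $|s|$. The polygon is \emph{simple} if its sides have positive length and form a Jordan curve.
\item For corners $A,B$ of $D$, we write $AB$ for the distance between the corresponding vertices. It equals $|u|$, where $u$ is an arc joining $A$ and $B$.
\item The \emph{vertex permutation} sends the corner before a side $s$ to the corner after the side $s^{-1}$.
\end{itemize}
\end{nota}

Since a system has one vertex, the vertex permutation of $w$ is a single cycle. In particular $ss^{-1}$ is never a subword. A balanced arc $u$, closed up into a cyclic word, has its own vertex permutation. This too is a single cycle, because a cycle missing the corner at which $u$ was closed up would be a proper cycle for $w$.

\section{Actions of Handle Groups}

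The following proposition is contained in Goldman's work on the one-holed torus \cite{G03}. We include the short proof.

\begin{prop}\label{trace}
If $\rho$ is totally hyperbolic and $(a,b)$ is a handle pair, then $\kappa(a,b)\notin[-2,18]$.
\end{prop}

\begin{proof}
Write $\kappa=\kappa(a,b)$. The commutator is hyperbolic, so $|\kappa|>2$. Suppose that $2<\kappa\le18$.

Given any basis of the handle group, lift its two elements to matrices of traces $p,q>2$, and let $t$ be the trace of their product. Then $|t|>2$ and
\[ \kappa=p^2+q^2+t^2-pqt-2. \]
If $t<-2$, this gives $\kappa>18$. So $t>2$ for every basis.

Any two of $a,b,(ab)^{-1}$ form a basis, so we may assume that $p\le q\le t$. The basis $(a,b^{-1})$ has traces $(p,q,t')$, where $t$ and $t'$ are the roots of
\[ f(X)=X^2-pqX+p^2+q^2-2-\kappa. \]
Since $q^2\ge p^2>p+2$,
\[ (q-t)(q-t')=f(q)=(p-2)(p+2-q^2)-(\kappa-2)<-(\kappa-2). \]
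Hence $t'<q<t$ and $t-t'>2\sqrt{\kappa-2}$. So the sum of the three traces can always be lowered by a fixed positive amount. This is impossible, since the sum always exceeds $6$.
\end{proof}

In terms of displacements, the proposition takes the following form.

\begin{cor}\label{disp}
If $\rho$ is totally hyperbolic and $(a,b)$ is a handle pair, then for every choice of $x$,
\[ \text{\rm(i)}\quad \sinh\frac{|a|}2\,\sinh\frac{|b|}2>1,\qquad\qquad
\text{\rm(ii)}\quad \sinh\frac{|a|}2\,\sinh\frac{|b^{-1}ab|}2>1. \]
\end{cor}

\begin{proof}
Conjugate so that $x=i$ in the upper half-plane. Write a lift of $\rho(a)$ as $\tau I+V$, where
\[ V=\begin{pmatrix} v_1&v_2+v_3\\ v_2-v_3&-v_1\end{pmatrix}. \]
On traceless matrices put $\langle V,W\rangle=\frac12\tr(VW)=v_1w_1+v_2w_2-v_3w_3$. The determinant condition is $\tau^2=1+\langle V,V\rangle$, and the sum of the squares of the entries is $2\cosh|a|$. It follows that $v_1^2+v_2^2=m^2$, where $m=\sinh(|a|/2)$. Since $\rho(a)$ is hyperbolic, $0<\langle V,V\rangle\le m^2$ and $|v_3|<m$. If $W$ and $m'$ come in the same way from a second hyperbolic element, then $|\langle V,W\rangle|\le2mm'$.

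For (i), take the second element to be $\rho(b)$. The trace identity used above becomes
\[ \kappa=2+4\bigl(\langle V,W\rangle^2-\langle V,V\rangle\langle W,W\rangle\bigr). \]
If $mm'\le1$, then $-2\le\kappa\le18$, contrary to Proposition \ref{trace}.

For (ii), take the conjugate lift $\tau I+W$ of $\rho(b^{-1}ab)$. Now $\langle V,V\rangle=\langle W,W\rangle\le mm'$, and
\[ \kappa=\tr\bigl((\tau I+V)(\tau I-W)\bigr)=2+2\langle V,V\rangle-2\langle V,W\rangle. \]
If $mm'\le1$, then $-2\le\kappa\le8$, again a contradiction.
\end{proof}

\begin{rem}
Inequality (i) implies $(e^{|a|}-1)(e^{|b|}-1)>4$. This is the two-generator inequality used in \cite[Section 3]{Hou}, with $1$ in place of the critical exponent. Here it holds with no discreteness assumption.
\end{rem}

\section{Sufficient Conditions}

Let $\mathcal{B}$ be the set of representations $\rho$ such that $P(\rho,\Sigma)$ is simple for some system $\Sigma$ and some $x$. A small perturbation of the vertices of a simple polygon leaves it simple, so $\mathcal{B}$ is open. It is also invariant under conjugation and under $\Mod(S)$.

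\begin{prop}\label{suff}
Every $\rho\in\mathcal{B}$ is the holonomy of a branched hyperbolic structure which is smooth away from $*$.
\end{prop}

\begin{proof}
The universal cover $\widetilde S$ is tiled by translates of $D$. Send the lifts of $*$ equivariantly to the orbit of $x$, and send the edges of the tiling to geodesic segments. This maps $\partial D$ homeomorphically onto $P(\rho,\Sigma)$. Extend it to a homeomorphism of $D$ onto the region bounded by the polygon, and then equivariantly to a map $f:\widetilde S\to\HH$.

Since $G$ preserves orientation, $f$ has the same orientation on every tile. So $f$ is a local homeomorphism across the edges, and a branched covering near each vertex. The pullback metric is the required structure.
\end{proof}

We shall also need points of $\mathcal{B}$ near which no representation is totally hyperbolic.

\begin{lem}\label{example}
Let $0<|e|\le2g-3$. There is a nonempty open set of representations of Euler class $e$ which lie in $\mathcal{B}$ and are not totally hyperbolic.
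\end{lem}

\begin{proof}
After a reflection we may assume that $e>0$. Choose $\epsilon<1$ so small that the regular $4g$-gon of side $\epsilon$ has area less than $2\pi$, and let $R_0$ be its circumradius. For $R\ge R_0$, inscribe in a circle of radius $R$ a convex $4g$-gon $P_R$ with four consecutive sides of length $\epsilon$ and the other $4g-4$ sides equal to each other.

Cut $P_R$ into isosceles triangles from the centre. In the four triangles with base $\epsilon$, the base angles are at most $\arccos\tanh(\epsilon/2)<\pi/2$. In the others, the base angles tend to $0$ as $R\to\infty$. So for large $R$ the angle sum of $P_R$ is less than $4\pi$, and its area exceeds $(4g-2)\pi-4\pi=2\pi(2g-3)$. By continuity, some $P_R$ has area $2\pi e$.

The angle sum of this polygon is $2\pi(2g-1-e)$. Glue its sides in the pattern $[a_1,b_1]\cdots[a_g,b_g]$, starting with the four sides of length $\epsilon$. The result is a branched hyperbolic surface. Its holonomy lies in $\mathcal{B}$, has Euler class $e$, and satisfies $|a_1|=|b_1|=\epsilon<1$. All nearby representations lie in $\mathcal{B}$ and violate Corollary \ref{disp}(i).
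\end{proof}

\section{Selection of Generators}

In this section and the next, $\rho$ is a fixed totally hyperbolic representation. It may be indiscrete, so a shortest system for $\rho$ need not exist. We therefore allow limits.

Let $\mathcal{O}\subset\Hom(\pi,G)$ be the closure of the set of representations $\rho\circ\phi_*$, where $\phi$ ranges over the orientation-preserving homeomorphisms of $(S,*)$. For $\sigma\in\mathcal{O}$ and a system $\Sigma$, put
\[ L(\sigma,\Sigma)=\sum_{s\in\Sigma}|s|_\sigma. \]

\begin{lem}\label{exist}
The function $L$ attains its minimum. Moreover, every $\sigma\in\mathcal{O}$ has the following properties.
\begin{itemize}
\item[\rm(i)] If $\gamma$ is a simple loop and $\sigma(\gamma)x=x$, then $\sigma(\gamma)=1$.
\item[\rm(ii)] Every loop $s$ of every system has $|s|_\sigma>0$.
\end{itemize}
\end{lem}

\begin{proof}
Up to homeomorphism there are finitely many systems, $\mathcal{O}$ is invariant, and $L(\sigma,\phi\Sigma)=L(\sigma\circ\phi_*,\Sigma)$. So it suffices to minimize over finitely many $\Sigma$. Each $\Sigma$ generates $\pi$, so the sublevel sets of $L(\cdot,\Sigma)$ in $\mathcal{O}$ are compact. Hence the minimum is attained.

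Every $\rho\circ\phi_*$ is totally hyperbolic, and being elliptic is an open condition. So $\sigma(\gamma)$ is not elliptic, which gives (i). A loop $s$ of a system is non-separating, so it belongs to a handle pair $(s,b)$. Corollary \ref{disp}(i) passes to the limit and gives $\sinh(|s|_\sigma/2)\sinh(|b|_\sigma/2)\ge1$. This gives (ii).
\end{proof}

We call a pair $(\sigma,\Sigma)$ at which $L$ is least a \emph{shortest pair}.

\begin{lem}\label{diag}
Let $(\sigma,\Sigma)$ be a shortest pair. If the corners $A,B$ split the loop $s$, then $AB\ge|s|$.
\end{lem}

\begin{proof}
If $A$ and $B$ are adjacent, they bound a side labelled $s^{\pm1}$, and equality holds. Otherwise cut $D$ along the diagonal from $A$ to $B$. Each of the two pieces contains one of the sides $s^{\pm1}$, and gluing the pieces along these sides gives a disc. So replacing $s$ by the diagonal gives a new system. This Nielsen move changes $L$ by $AB-|s|$, which must be nonnegative.
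\end{proof}

\begin{prop}\label{nocross}
Let $(\sigma,\Sigma)$ be a shortest pair. Then $P(\sigma,\Sigma)$ has the following properties.
\begin{itemize}
\item[\rm(i)] If two corners give the same vertex, the arcs joining them are balanced.
\item[\rm(ii)] No vertex lies in the interior of a side.
\item[\rm(iii)] No two sides cross transversally at an interior point of both.
\end{itemize}
Consequently, two sides which meet either meet only in a common endpoint or have both endpoints in common.
\end{prop}

\begin{proof}
Part (i) follows from Lemma \ref{diag} and Lemma \ref{exist}(ii).

For each loop $s$, colour the corners of $D$ by a function $f_s$ with values in $\mathbb{Z}/2$ which changes exactly across the two sides $s^{\pm1}$. Two corners split $s$ if and only if their colours differ.

For (ii), suppose that the vertex of a corner $C$ lies in the interior of a side with corners $A,B$ and label $s^{\pm1}$. Since $f_s(A)\ne f_s(B)$, one of the pairs $\{C,A\}$ and $\{C,B\}$ splits $s$. But $CA<|s|$ and $CB<|s|$, contrary to Lemma \ref{diag}.

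For (iii), suppose that a side with corners $A,B$ and label $s^{\pm1}$ crosses a side with corners $C,E$ and label $t^{\pm1}$. The triangle inequality through the crossing point gives
\begin{equation}\label{two}
AE+CB<|s|+|t|.
\end{equation}
This remains true if $A$ and $B$ are interchanged, or if $C$ and $E$ are. There are two cases.

\emph{Case $(A)$: $s$ and $t$ are different loops.} Then $f_s(A)\ne f_s(B)$ and $f_s(C)=f_s(E)$. Name $A,B$ so that $f_s(A)\ne f_s(C)=f_s(E)$. In the same way, name $C,E$ so that $f_t(C)\ne f_t(A)=f_t(B)$. Then $\{A,E\}$ splits $s$ and $\{C,B\}$ splits $t$.

\emph{Case $(B)$: $s$ and $t$ are the same loop.} Then $f_s(A)\ne f_s(B)$ and $f_s(C)\ne f_s(E)$. Name $C,E$ so that $f_s(A)\ne f_s(E)$. Then both $\{A,E\}$ and $\{C,B\}$ split $s$.

In either case Lemma \ref{diag} gives $AE+CB\ge|s|+|t|$, contrary to \eqref{two}.

For the last assertion, note that if two sides overlap in a segment, then by (ii) each end of that segment is an endpoint of both sides.
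\end{proof}

\section{The Polygon of a Shortest Pair is Simple}

This section is devoted to the following theorem.

\begin{thm}\label{simple}
If $(\sigma,\Sigma)$ is a shortest pair, then $P(\sigma,\Sigma)$ is simple.
\end{thm}

By Proposition \ref{nocross}, it remains to exclude repeated vertices. Call an arc \emph{null} if its two end corners give the same vertex. A null arc $u$ is balanced, and $\sigma(u)=1$ by Lemma \ref{exist}(i). Its complement is null as well. By a \emph{rotation} of a word we mean a cyclic permutation of its letters.

\begin{lem}\label{slide}
Let $(\sigma,\Sigma)$ be a shortest pair with word $uz$, where $u$ is null. Let $u^*$ and $z^*$ be any rotations of $u$ and $z$. Then there is a shortest pair $(\sigma,\Sigma^*)$ with word $u^*z^*$, in which corresponding letters have the same images under $\sigma$ as before.
\end{lem}

\begin{proof}
Since $z$ is balanced, we can write $z=s\,z_1\,s^{-1}z_2$. The arc $us$ splits $s$. Replace $s$ by the diagonal $s'=us$, as in Lemma \ref{diag}. The new word is
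\[ s'\,z_1\,s'^{-1}\,u\,z_2. \]
Since $\sigma(s')=\sigma(s)$, the new pair is again shortest. The effect is to move the block $u$ from the corner of the cyclic word $z$ before $s$ to the corner after $s^{-1}$.

The vertex permutation of $z$ is a single cycle. So by repeating this move we can put $u$ at any corner of $z$, which realizes any $z^*$. The arc $z^*$ is null, and exchanging the roles of the two arcs realizes any $u^*$.
\end{proof}

\begin{lem}\label{prefix}
A balanced arc $u$ has a rotation none of whose nonempty proper initial subwords is balanced.
\end{lem}

\begin{proof}
Regard $u$ as a cyclic word. If it has no nonempty proper balanced cyclic subword, any rotation will do. Otherwise let $y$ be a shortest such subword, and start the rotation at a corner interior to $y$. Write $y=y'y''$, with this corner between $y'$ and $y''$.

Suppose that $q$ is a nonempty proper balanced initial subword of this rotation. As sets of sides, $q\cap y$ and $y\setminus q$ are both closed under the side pairing. If $q$ does not meet $y'$, then $q\cap y$ is a nonempty initial subword of $y''$. If $q$ meets $y'$, then $y\setminus q$ is a nonempty final subword of $y'$. Either way we have a balanced subword shorter than $y$, a contradiction.
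\end{proof}

\begin{lem}\label{cover}
Let $u$ be a null arc which traces a simple closed polygon. For each corner $c$ of the cyclic word $u$, let $Q_c$ be the polygon traced from $x$ by the rotation of $u$ starting at $c$. Then the closed interior angles at $x$ of the polygons $Q_c$ cover all directions at $x$.
\end{lem}

\begin{proof}
The $Q_c$ are images of one another under elements of $G$, so they have the same orientation, say counterclockwise. Let $c$ be the corner before a side $s$, and let $c'$ be the corner after $s^{-1}$. The segment from $x$ to $\sigma(s)x$ is the first side of $Q_c$ and, reversed, the last side of $Q_{c'}$. So the interior angle of $Q_{c'}$ at $x$ adjoins that of $Q_c$ on its clockwise side. Following the vertex permutation, these angles turn clockwise without gaps until they return to the starting direction. Hence they make at least one full turn.
\end{proof}

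\begin{proof}[Proof of Theorem \ref{simple}]
Suppose that there is a null arc. Inside it choose a null arc $u_1$ which is minimal under inclusion, and inside its complement choose another minimal null arc $u_2$. Each $u_i$ traces a closed polygon $P_i$ with distinct vertices. It has more than two sides, because $ss^{-1}$ is not a subword of $w$. By Proposition \ref{nocross}, $P_i$ is simple. Let $\alpha_i$ be the area that it encloses. We shall show that $\alpha_1<\alpha_2$. By symmetry also $\alpha_2<\alpha_1$, which is absurd.

Write $w=u_1z$. As a cyclic word, $z=u_2z'$, where $z'$ is possibly empty and $\sigma(z')=1$. Let $u_1^*$ be a rotation of $u_1$ given by Lemma \ref{prefix}. It traces from $x$ a simple polygon $P_1^*$ congruent to $P_1$.

Apply Lemma \ref{cover} to $u_2$. There is a corner $c$ of $u_2$ such that the initial direction of the first side of $P_1^*$ lies in the closed interior angle of $Q_c$ at $x$. Write $u_2=u_2'u_2''$, with $c$ the corner before $u_2''$. By Lemma \ref{slide} there is a shortest pair with word
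\[ u_1^*\,z^*,\qquad z^*=u_2''\,z'\,u_2'. \]
Since $\sigma(u_1^*)=\sigma(z')=1$, the sides of $u_1^*$ trace $P_1^*$ and the sides of $u_2''$ and $u_2'$ together trace $Q_c$.

We claim that $P_1^*$ and $Q_c$ meet only at $x$. Otherwise, by Proposition \ref{nocross}, a corner interior to $u_1^*$ gives the same vertex as a corner of $z^*$. The arc between these corners is then balanced. It consists of a nonempty proper final subword of $u_1^*$ followed by an initial subword of $z^*$. No side of $u_1^*$ is paired with a side of $z^*$, so that final subword is balanced. Hence so is the complementary initial subword of $u_1^*$. This contradicts the choice of $u_1^*$ and proves the claim.

By the claim, the first side of $P_1^*$ does not run along a side of $Q_c$. So it enters the open region bounded by $Q_c$. The set $P_1^*\setminus\{x\}$ is connected and misses $Q_c$, so it lies entirely in that region. Therefore $\alpha_1<\alpha_2$.

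So there is no null arc. The vertices of $P(\sigma,\Sigma)$ are distinct, and Proposition \ref{nocross} shows that it is simple.
\end{proof}

\begin{cor}\label{inB}
Every totally hyperbolic representation lies in $\mathcal{B}$.
\end{cor}

\begin{proof}
By Lemma \ref{exist} and Theorem \ref{simple}, the set $\mathcal{O}$ meets $\mathcal{B}$. Since $\mathcal{B}$ is open, it contains some $\rho\circ\phi_*$. Since it is invariant, it contains $\rho$.
\end{proof}

\section{A Lower Bound on the Area}

\begin{thm}\label{areathm}
Let $Y$ be a branched hyperbolic surface of genus $g$ which is smooth away from one point $p$ and has totally hyperbolic holonomy. Then
\[ \area(Y)\ge\Bigl(1-\frac1{\sqrt2}\Bigr)\pi g. \]
\end{thm}

We take $*=p$, and we let $x$ be the developed image of the base lift of $p$. Then $|\gamma|$ is at most the length in $Y$ of any loop representing $\gamma$.

Let $C$ be the cut locus of $p$, that is, the boundary of its Dirichlet cell. It is a finite geodesic graph, and $Y\setminus C$ is an open disc swept out by the shortest paths from $p$. A point $q\in C$ which is not a vertex is joined to $p$ by exactly two shortest paths. These form a simple loop $\gamma_q$. Loops $\gamma_q$ with different $q$ meet only at $p$.

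Choose $r<\arcsinh 1$ such that the set of points at distance $r$ from $p$ contains no vertex of $C$ and is transverse to $C$. This excludes only finitely many values. Let $B$ be the closed ball of radius $r$ about $p$, and let $W_1,\dots,W_n$ be the closures of the components of $Y\setminus B$. These are compact surfaces whose boundaries consist of arcs of circles of radius $r$, meeting at corners $q\in C$. If the two shortest paths to a corner $q$ meet at the angle $\beta(q)\in(0,\pi)$, then the interior angle of $W_j$ at $q$ is $\pi-\beta(q)$.

Let $h_j$ be the genus of $W_j$ and $m_j$ its number of boundary components. Let $\beta_j$ be the sum of $\beta(q)$ over its corners, and let $\theta_j\sinh r$ be the length of its boundary. Thus $\theta_j$ is the measure of the set of directions at $p$ whose shortest paths end on $\partial W_j$.

\begin{lem}\label{planar}
The surface $B$ has genus zero. Consequently $g=\sum_j(h_j+m_j-1)$.
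\end{lem}

\begin{proof}
Take a loop at $p$ in $B$, and make it transverse to $C$. Since $Y\setminus C$ is simply connected, the loop is homotopic in $Y$ to a product of loops $\gamma_q^{\pm1}$ with $q\in C\cap B$.

If $B$ had positive genus, it would contain two loops with nonzero algebraic intersection number. So two of the loops $\gamma_q$ would have nonzero intersection number. They would cross at $p$ and form a handle pair. Both have length at most $2r<2\arcsinh1$, contrary to Corollary \ref{disp}(i).

Since $B$ is connected, $\chi(B)=2-\sum_jm_j$. The formula now follows from $\chi(Y)=\chi(B)+\sum_j\chi(W_j)$.
\end{proof}

\begin{lem}\label{annulus}
If $W_j$ is an annulus, then $\beta_j>\pi$.
\end{lem}

\begin{proof}
Choose a point off $C$ on each boundary circle of $W_j$, and join these two points to $p$ by their shortest paths. Join them to each other by a simple arc across $W_j$. The three paths form a simple loop $b$ which crosses the core of the annulus once.

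Let $a$ and $a'$ be the two boundary circles, based at $p$ by the two shortest paths. With suitable orientations, $(a,b)$ is a handle pair and $a'=b^{-1}ab$. By Corollary \ref{disp}(ii) and the concavity of $\log\sinh$,
\[ |a|+|a'|>4\arcsinh1>\pi. \]

Each circular arc of $\partial W_j$ bounds a sector with apex $p$. So $a$ is the product of the loops $\gamma_q^{\pm1}$ over the corners $q$ of its circle, and likewise for $a'$. The loop $\gamma_q$ develops to two segments of length $r$ meeting at the angle $\beta(q)$. Hence
\[ \sinh\frac{|\gamma_q|}2=\sinh r\,\sin\frac{\beta(q)}2\le\frac{\beta(q)}2, \]
and so $|\gamma_q|\le\beta(q)$. The triangle inequality gives $|a|+|a'|\le\beta_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{areathm}]
The surface $W_j$ contains no cone point, and its boundary arcs have geodesic curvature $-\coth r$. The Gauss--Bonnet formula gives
\[ \area(W_j)+\theta_j\cosh r=\beta_j-2\pi\chi(W_j). \]
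We claim that
\begin{equation}\label{each}
\area(W_j)+\theta_j\cosh r\ge\pi(h_j+m_j-1).
\end{equation}
For a disc the right side is zero. For an annulus this is Lemma \ref{annulus}. In all other cases $3h_j+m_j\ge3$, so that
\[ -2\chi(W_j)=4h_j+2m_j-4\ge h_j+m_j-1. \]
This proves \eqref{each}.

The shortest paths from $p$ to $\partial W_j$ sweep out sectors of $B$ of total area $\theta_j(\cosh r-1)$. These sectors have disjoint interiors. By \eqref{each} and Lemma \ref{planar},
\begin{align*}
\area(Y)&\ge\sum_j\bigl(\area(W_j)+\theta_j(\cosh r-1)\bigr)\\
&\ge\Bigl(1-\frac1{\cosh r}\Bigr)\sum_j\bigl(\area(W_j)+\theta_j\cosh r\bigr)
\ge\Bigl(1-\frac1{\cosh r}\Bigr)\pi g.
\end{align*}
Now let $r$ tend to $\arcsinh1$, so that $\cosh r$ tends to $\sqrt2$.
\end{proof}

\section{Proof of Main Theorem}

Let $\mathcal{NH}^e\subset\mathcal{M}^e$ be the set of classes which are not totally hyperbolic. We use the following published result.

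\begin{thm}[March\'e--Wolff \cite{MW}]\label{MW}
Let $g\ge2$, $|e|\le2g-3$ and $(g,e)\ne(2,0)$. Then $\Mod(S)$ acts ergodically on $\mathcal{NH}^e$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{TH}]
The first assertion follows from Corollary \ref{inB} and Proposition \ref{suff}. The resulting surface has area $2\pi|e(\rho)|$. So Theorem \ref{areathm} gives $|e(\rho)|\ge(2-\sqrt2)g/4$, and $(2-\sqrt2)/4>0.146>1/7$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{erg}]
By Theorem \ref{TH}, no representation of Euler class $e$ is totally hyperbolic. Hence $\mathcal{NH}^e=\mathcal{M}^e$, and Theorem \ref{MW} applies when $g\ge3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal{B}^e\subset\mathcal{M}^e$ be the set of classes of representations in $\mathcal{B}$. It is open and $\Mod(S)$-invariant. By Proposition \ref{suff}, it consists of holonomies of branched hyperbolic structures with at most one cone point. By Corollary \ref{inB}, it contains $\mathcal{M}^e\setminus\mathcal{NH}^e$.

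If $|e|=2g-2$, every point of $\mathcal{M}^e$ is Fuchsian \cite{G88} and hence totally hyperbolic. So $\mathcal{B}^e=\mathcal{M}^e$.

If $0<|e|\le2g-3$, Lemma \ref{example} shows that the invariant set $\mathcal{B}^e\cap\mathcal{NH}^e$ contains a nonempty open subset of $\mathcal{M}^e$. It therefore has positive measure. By Theorem \ref{MW}, it has full measure in $\mathcal{NH}^e$. Hence $\mathcal{B}^e$ has full measure in $\mathcal{M}^e$.
\end{proof}

\end{document}
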